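\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{conj}[theo]{Conjecture}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\title{Kimura's relation for $1$-cycles on cubic fourfolds\\
and for $0$-cycles on the associated hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Kimura's conjecture predicts that the antisymmetrized product of
sufficiently many $1$-cycles on a smooth cubic fourfold is
rationally equivalent to $0$. We prove this for homologically
trivial $1$-cycles on all smooth cubic fourfolds, together with the
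analogous statements for Gushel--Mukai fourfolds and Debarre--Voisin
hypersurfaces. We deduce the same relation for $0$-cycles on
infinitely many locally complete families of hyper-K\"ahler
manifolds. The main step shows that the motives involved are
generically direct summands of motives of elliptic surfaces.
\end{abstract}

\section{Introduction}

Varieties are defined over $\C$ and Chow groups have rational
coefficients. For cycles $z_1,\ldots,z_n$ on a smooth projective
variety $X$, we write
$$z_1\wedge\ldots\wedge z_n:=\sum_{s\in\mathfrak{S}_n}{\rm sgn}(s)\,
z_{s(1)}\times\ldots\times z_{s(n)}\in CH(X^n).$$
If $\pi\in CH(X\times X)$ is a projector, we denote by
$$\wedge^n\pi:=\frac{1}{n!}\sum_{s\in\mathfrak{S}_n}{\rm sgn}(s)\,
{\rm Graph}(s)\circ\pi^{\otimes n}\in CH(X^n\times X^n)$$
the projector defining the $n$-th exterior power of the motive
$(X,\pi)$. In the even case, the conjecture of Kimura and O'Sullivan
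reads as follows:

\begin{conj}\label{kimura} (cf. \cite{kimura})
If the cohomology of $(X,\pi)$ has dimension $b$ and lies in even
degree, then $\wedge^n\pi=0$ for $n>b$.
\end{conj}

It implies that homologically trivial endomorphisms of $(X,\pi)$ are
nilpotent, and for this reason it is one of the main approaches to
Bloch's conjecture on correspondences \cite{bloch}. Surfaces with
$p_g=0$ are treated in the recent preprint \cite{openai}. The next
case is that of motives whose Hodge structure is of $K3$ type. Here
the results in the literature proceed by comparison with an abelian
variety. This was done by Voisin for $K3$ surfaces of low degree,
assuming the variational Hodge conjecture \cite{catanesebarlow}, and
it has been done unconditionally for special families, for example in
\cite{floccarifu} for $K3$ surfaces and in \cite{laterveer} for cubic
fourfolds. For the very general cubic fourfold, no algebraic
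correspondence of this kind is known.

In this paper we prove part of Conjecture \ref{kimura},
unconditionally, for all members of the three classical families of
Fano varieties of $K3$ type. Let $X$ be one of the following smooth
varieties, of dimension $2c+2$:

\smallskip
(a) a cubic fourfold in $G=\PP^5$, with $c=1$;

(b) a Gushel--Mukai fourfold, by which we mean the complete
intersection of a hyperplane and a quadric in $G=G(2,5)$, with $c=1$;

(c) a Debarre--Voisin hypersurface, that is, a hyperplane section of
$G=G(3,10)$, with $c=9$.
\smallskip

The vanishing cohomology of $X$ is a Hodge structure of level $2$
with $h^{c+2,c}=1$. It is cut out by a projector $\pi_X$ (see Section
\ref{sec3}), which acts as the identity on $CH_c(X)_{hom}$. This
group is infinite dimensional in the sense of Mumford. Our main
result says that it is finite dimensional in the sense of Kimura.

\begin{theo}\label{main}
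There is an integer $n_0$ such that, for every $X$ of type (a), (b)
or (c) and every $n\geq n_0$, the following hold.

(i) For all $z_1,\ldots,z_n\in CH_c(X)_{hom}$, we have
$z_1\wedge\ldots\wedge z_n=0$ in $CH_{cn}(X^n)$.

(ii) The cycle $\wedge^n\pi_X$ is rationally equivalent to a cycle
supported on $T\times X^n$, where $T\subset X^n$ is closed of
codimension $\geq cn+\lfloor n/n_0\rfloor$. It acts as $0$ on
$CH_k(X^n)$ for
$$k<cn+\lfloor n/n_0\rfloor\quad\mbox{and for}\quad
k>(c+2)n-\lfloor n/n_0\rfloor.$$
\end{theo}

In cases (a) and (b), the moduli spaces of stable objects in the
Kuznetsov component of $X$, for a primitive Mukai vector and a
generic stability condition, are projective hyper-K\"ahler manifolds.
They form infinitely many locally complete families, of unbounded
dimension and degree (cf. \cite{blmnps}, \cite{ppz}). The variety of
lines of a cubic fourfold and the Lehn--Lehn--Sorger--van Straten
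eightfold are among them (cf. \cite{lpz}).

\begin{coro}\label{corohk}
Let $M$ be such a moduli space. There is an integer $N$, depending
only on $\dim M$, such that $z_1\wedge\ldots\wedge z_N=0$ in
$CH_0(M^N)$ for all $z_1,\ldots,z_N\in CH_0(M)$.
\end{coro}

In the proof, elliptic surfaces take the place of the missing abelian
variety. By an elliptic surface we mean a smooth projective surface
with a genus one fibration over a curve. We denote by $\mathbb{L}$
the Lefschetz motive.

\begin{theo}\label{summand}
Let $X$ be very general of type (a), (b) or (c). There are elliptic
surfaces $Y_1,\ldots,Y_r$ such that the Chow motive $(X,\pi_X)$ is a
direct summand of $\bigoplus_jh(Y_j)\otimes\mathbb{L}^c$.
\end{theo}

\begin{coro}\label{cororeduction}
If the motives of elliptic surfaces are finite dimensional, then so
is the motive of every variety of type (a), (b) or (c).
\end{coro}

\begin{rema}{\rm We do not prove that $\wedge^n\pi_X$ vanishes, so
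Conjecture \ref{kimura} remains open for these varieties, and so does
Bloch's conjecture for their self-correspondences. We do not compute
$n_0$ either. The analogue of Voisin's conjecture \cite{voisinself}
predicts that (i) holds already for $n=2$.}
\end{rema}

Section \ref{sec1} establishes the vanishing statement that we need
for elliptic surfaces. It rests on a factorization of $2\times2$
polynomial matrices, which provides a second action of the symmetric
group on a quotient of $Y^n$. For this action the orbit space is
fibered in Fano varieties. Such refactorizations are the usual source
of Yang--Baxter maps (cf. \cite{surisveselov}, \cite{abs}), and the
resulting model is a geometric form of the Radon transform in
Drinfeld's construction \cite{drinfeld}.

In Section \ref{sec2}, we construct elliptic surfaces which are not
Lagrangian in the hyper-K\"ahler fourfolds attached to $X$. We obtain
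them by deforming bielliptic curves on $K3$ surfaces, using the
dimension estimate of Ran \cite{ran}. Elliptic curves in
hyper-K\"ahler fourfolds were studied from the enumerative point of
view by Nesterov and Oberdieck \cite{nesterov}. In Section
\ref{sec3}, we pass from cohomology to Chow groups by Voisin's method
of spreading correspondences over the universal family
(cf. \cite{genhodgebloch}, \cite{catanesebarlow}), and prove the
results stated above.

\section{$0$-cycles on powers of an elliptic surface\label{sec1}}

Let $C$ be a smooth connected projective curve of genus $g$. Let
$\lambda$ be a nonconstant rational function on $C$ whose polar
divisor is of the form $2A$, and let $m=\deg A$. Let $Y\rightarrow C$
be a smooth projective model of the Legendre curve
\begin{equation}\label{legendre}
y^2=s(s+1)(s+\lambda)
\end{equation}
on which the involution $\iota:y\mapsto-y$ is regular. For $x\in Y$
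we put $\overline{x}:=x-\iota x\in CH_0(Y)$.

\begin{prop}\label{propell}
If $n$ is even and $n\geq g+m$, then
$\overline{x}_1\wedge\ldots\wedge\overline{x}_n=0$ in $CH_0(Y^n)$ for
all $x_1,\ldots,x_n\in Y$.
\end{prop}

We first change coordinates. Set $p=s/(s+1)$ and
$q=\lambda/(s+\lambda)$. The map $(s,\lambda)\mapsto(p,q)$ is
birational. After dividing $y$ by $(s+1)(s+\lambda)$, we get the
equations
\begin{equation}\label{pq}
y^2=(1-p)(1-q),\qquad pq=\lambda y^2.
\end{equation}
Let $w$ be an indeterminate and let $z=w^2$. We introduce the matrix
$$N(p,q)=\begin{pmatrix}p&(1-p)w\\(1-q)w&q\end{pmatrix},
\qquad\det N(p,q)=(1-p)(1-q)(\lambda-z).$$
When $w^2=\lambda$, its kernel is spanned by the column vector
$(-w,s)$.

Write $n=2k$. A product of $n$ such matrices has the form
\begin{equation}\label{product}
\begin{pmatrix}a(z)&w\,b(z)\\w\,v(z)&d(z)\end{pmatrix},
\end{equation}
where $\deg a,\deg d\leq k$, $\deg b,\deg v\leq k-1$, and
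$a(1)+b(1)=v(1)+d(1)=1$. The matrices satisfying these conditions
form an affine space $\mathcal{M}_n$ of dimension $2n$.

Let $U$ be the $n$-dimensional variety of first rows $u=(a,b)$ such
that $a$ has $k$ distinct roots $r_1,\ldots,r_k$, none of which is a
root of $z(z-1)b$. For $u\in U$, consider the linear map
$$\C[z]_{\leq k-1}\oplus\C[z]_{\leq k}\rightarrow\C[z]_{\leq n},
\qquad(v,d)\mapsto ad-zbv.$$
If $ad=zbv$, then $a$ divides $v$, so $v=d=0$. The map is thus
bijective, and we can define a linear form $\ell_u$ on
$\C[z]_{\leq n}$ by
$$\ell_u(ad-zbv)=v(1)+d(1).$$
The determinant identifies the matrices of $\mathcal{M}_n$ having
first row $u$ with the polynomials $P$ such that $\ell_u(P)=1$.

\begin{lemm}\label{factor}
Let $N_i=N(p_i,q_i)$, with parameters $(s_i,\lambda_i)$, and let $u$
be the first row of $N_1\cdots N_n$.

(i) The map $(N_1,\ldots,N_n)\mapsto(u,\lambda_1,\ldots,\lambda_n)$
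is a birational map to $U\times\mathbb{A}^n$, and
\begin{equation}\label{radon}
\prod_i(1-p_i)(1-q_i)\cdot\ell_u\Big(\prod_i(\lambda_i-z)\Big)=1.
\end{equation}
In particular, a general matrix of $\mathcal{M}_n$ has exactly one
factorization for each ordering of the roots $\lambda_i$ of its
determinant.

(ii) The map $u\mapsto{\rm Ker}\,\ell_u$ from $U$ to the space of
hyperplanes of $\C[z]_{\leq n}$ is dominant.
\end{lemm}
{\bf Proof.} (i) Let the $N_i$ be general. At $w=\sqrt{\lambda_n}$,
the matrices $N_1,\ldots,N_{n-1}$ are invertible, so the product has
the same kernel as $N_n$. The product and $\lambda_n$ therefore
determine $s_n$, hence $N_n$. By induction, the product and the
ordered set of the $\lambda_i$ determine all the $N_i$. It follows
that the product map is generically finite, hence dominates
$\mathcal{M}_n$, and so $u\in U$. Formula (\ref{radon}) is the
equality $\ell_u(\det(N_1\cdots N_n))=1$. It shows that $u$ and the
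$\lambda_i$ determine the determinant, hence the product. Our map is
thus generically injective, and both sides have dimension $2n$.

(ii) Let $P=ad-zbv$. Since $b(1)=1-a(1)$, we have
$a(1)\ell_u(P)=P(1)+v(1)$. We also have
$v(r_j)=-P(r_j)/(r_jb(r_j))$, and Lagrange interpolation gives
$$a(1)\ell_u(P)=P(1)+\sum_{j=1}^k\gamma_jP(r_j),\qquad
\gamma_j=\frac{a(1)}{r_j(r_j-1)\,a'(r_j)\,b(r_j)}.$$
We may choose general values for the $r_j$ and the $b(r_j)$, and then
scale $a$ so that $a(1)=1-b(1)$. This scaling does not affect
$\gamma_j$, so the $r_j$ and $\gamma_j$ are general. The $2k+1$ linear
forms $P(1)$, $P(r_j)$, $P'(r_j)$ are independent on
$\C[z]_{\leq2k}$. Hence the map sending $(r_j,\gamma_j)$ to the
corresponding hyperplane has rank $2k$.
\cqfd

We now compare the two factorizations when $n=2$. Let
$\lambda_1,\lambda_2$ be general, and let $E_1,E_2$ be the
corresponding elliptic curves (\ref{pq}). For general points
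$x_i=(p_i,q_i,y_i)\in E_i$, Lemma \ref{factor} provides points
$x'_i=(p'_i,q'_i,y'_i)\in E_i$ such that
\begin{equation}\label{refactor}
N(p_1,q_1)N(p_2,q_2)=N(p'_2,q'_2)N(p'_1,q'_1),\qquad
y_1y_2=y'_1y'_2.
\end{equation}
Indeed, the square of the second equation follows from the first by
taking determinants. The pair $(x'_1,x'_2)$ is unique up to the
action of $(\iota,\iota)$.

\begin{lemm}\label{sign}
We have $\overline{x'_1}\times\overline{x'_2}
=-\,\overline{x}_1\times\overline{x}_2$ in $CH_0(E_1\times E_2)$.
\end{lemm}
{\bf Proof.} Let $K$ be a smooth projective model of
$(E_1\times E_2)/(\iota,\iota)$. Its function field is
$\C(s_1,s_2,y)$, where $y=y_1y_2$. The rule
$(x_1,x_2)\mapsto(x'_1,x'_2)$ defines a birational self-map $R$ of
$K$. It is not the identity, because the two matrices do not commute:
the coefficient of $w^2$ in the upper left entry of their product is
$(1-p_1)(1-q_2)$ or $(1-p_2)(1-q_1)$, according to the order.

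Setting $w=0$ in (\ref{refactor}), we see that $R$ preserves
$p_1p_2$ and $q_1q_2$, as well as $y$. The level curves of the first
two functions form two distinct pencils of bidegree $(1,1)$ in
$(s_1,s_2)$. Hence $\C(K)$ has degree at most $2$ over
$\C(p_1p_2,q_1q_2,y)$. This degree must then be $2$, and $R$ is the
Galois involution. As $p_1p_2q_1q_2=\lambda_1\lambda_2y^2$, the
subfield equals $\C(p_1p_2,y)$. The quotient of $K$ by $R$ is
therefore rational, and the class of $\xi+R\xi$ in $CH_0(K)$ is
independent of the general point $\xi$.

The cycle $\theta(x_1,x_2)=\overline{x}_1\times\overline{x}_2$ is
invariant under $(\iota,\iota)$, so $\theta$ is induced by a
correspondence from $K$. Thus $\theta(\xi)+\theta(R\xi)$ is constant.
The involution $y\mapsto-y$ commutes with $R$ and changes the sign of
$\theta$, so this constant is $0$.
\cqfd

{\bf Proof of Proposition \ref{propell}.} For general
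$D=t_1+\ldots+t_n\in C^{(n)}$, put $P_D=\prod_i(\lambda(t_i)-z)$. Let
$W$ be a smooth projective model of the double cover
$$\eta^2=\ell_u(P_D)$$
of $U\times C^{(n)}$, and let $\tau$ be the involution
$\eta\mapsto-\eta$. Let $x_i=(t_i,p_i,q_i,y_i)$ be general points of
$Y$. By Lemma \ref{factor}(i), the formula
$$\Psi(x_1,\ldots,x_n)=\Big(u,\ \sum_it_i,\ 1/\prod_iy_i\Big)$$
defines a dominant and generically finite rational map
$\Psi:Y^n\dashrightarrow W$.

We claim that a general point $\xi\in W$ is rationally equivalent to
$\tau\xi$. These two points lie in the same general fiber of
$W\dashrightarrow U\times{\rm Pic}^nC$. This fiber is a double cover
of the linear system $|D|=\PP^{n-g}$. The function $\ell_u(P_D)$ is
pulled back by the morphism
$$|D|\subset C^{(n)}\stackrel{\lambda}{\longrightarrow}
(\PP^1)^{(n)}=\PP(\C[z]_{\leq n})$$
from the quotient of $\ell_u$ by the leading coefficient. The divisor
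of the leading coefficient pulls back to twice a sum of $m$
hyperplanes, indexed by the points of $A$. By Lemma \ref{factor}(ii)
and Bertini's theorem, the divisor of $\ell_u$ pulls back to a smooth
hypersurface, which has degree $2m$. Our fiber is thus birational to
the double cover of $\PP^{n-g}$ branched along this hypersurface.
Since $m\leq n-g$, this is a Fano manifold. It is rationally
connected by \cite{campana}, \cite{kmm}, and the claim follows.

Let $\Theta$ be the self-correspondence of $Y^n$ given by
$\Theta(x_1,\ldots,x_n)=\overline{x}_1\wedge\ldots\wedge\overline{x}_n$.
By Lemma \ref{factor}(i), a point in a general fiber of $\Psi$ is
determined by an ordering of $D$ and a choice of the signs of the
$y_i$, with prescribed product. Any two points of this fiber are
therefore related by a sequence of moves of two kinds. The first
applies $\iota$ to two coordinates, and preserves $\Theta$. The
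second replaces a consecutive pair $(x_i,x_{i+1})$ by
$(x'_{i+1},x'_i)$ as in (\ref{refactor}). It also preserves $\Theta$,
because the sign of the transposition cancels the sign in Lemma
\ref{sign}. Hence, for general $x\in Y^n$,
$$(\deg\Psi)\,\Theta(x)=\Theta_*\Psi^*(\Psi(x)).$$
Applying $\iota$ to $x_1$ changes the sign of the left hand side. It
replaces $\Psi(x)$ by $\tau\Psi(x)$, so by the claim it does not
change the right hand side. Thus $\Theta(x)=0$ for general $x$, and
consequently for all $x$.
\cqfd

We will use this result in the following form.

\begin{coro}\label{coroell}
Every elliptic surface is dominated by an elliptic surface $Y$
carrying a projector $\varpi\in CH^2(Y\times Y)$ such that

(1) $\varpi$ acts as the identity on $H^{2,0}(Y)$;

(2) $\wedge^n\varpi$ acts as $0$ on $CH_0(Y^n)$ for all large $n$.
\end{coro}
{\bf Proof.} If the $j$-invariant is nonconstant, a finite base
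change brings the generic fiber to the form (\ref{legendre}), and we
may assume that $\lambda$ is a square. Take
$\varpi=(\Delta_Y-{\rm Graph}\,\iota)/2$. Then (1) holds because
$Y/\iota$ is ruled, and (2) follows from Proposition \ref{propell}.
If the $j$-invariant is constant, a finite base change makes the
surface birational to a product $C\times E$. Take for $Y$ a suitable
blow-up of $C\times E$ and for $\varpi$ the projector onto
$h^1(C)\otimes h^1(E)$. In this case $\wedge^n\varpi=0$ for large $n$
by \cite{kimura}.
\cqfd

\section{Elliptic surfaces in hyper-K\"ahler fourfolds\label{sec2}}

A general variety $X$ of type (a), (b) or (c) has an associated
polarized hyper-K\"ahler fourfold $(F,h)$ of $K3^{[2]}$ type. It is
respectively the variety of lines \cite{bd}, a double EPW sextic
\cite{im}, or the Debarre--Voisin fourfold \cite{dv}. By these
references, $(F,h)$ is general in its moduli space, and there is an
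algebraic correspondence inducing an isomorphism
$H^{c+2,c}(X)\cong H^{2,0}(F)$. The Beauville--Bogomolov square and
the divisibility of $h$ are respectively
\begin{equation}\label{types}
(6,2),\qquad(2,1),\qquad(22,2).
\end{equation}
The moduli space of polarized fourfolds of $K3^{[2]}$ type with given
square and divisibility is irreducible (see \cite{debarre} for this
and for (\ref{types})).

We call $X$ {\it generic} if the coefficients of its equations are
algebraically independent over $\Q$. The goal of this section is the
following result.

\begin{prop}\label{propexist}
In each of the cases (a), (b), (c), there exist a generic $X$, an
elliptic surface $Y$ and a morphism $Y\rightarrow F$ along which the
symplectic form of $F$ has nonzero pull-back.
\end{prop}

We start from the following data:

\smallskip
-- a $K3$ surface $S$ with holomorphic $2$-form $\sigma$;

-- a stable curve $\Gamma$ of genus $g$ with an unramified morphism
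$\nu:\Gamma\rightarrow S$;

-- a flat double cover $\rho:\Gamma\rightarrow E$ of a smooth curve
of genus $1$, with involution $\tau$, such that $(\rho,\nu)$ embeds
$\Gamma$ in $E\times S$.
\smallskip

They define a morphism $f:E\rightarrow S^{[2]}$. Contraction with
$\sigma$ identifies the normal bundle of $\nu$ with $\omega_\Gamma$.
The first order deformations of the stable map $\nu$ are thus
parameterized by $H^0(\Gamma,\omega_\Gamma)$, and each $\omega$ in
this space has a Kodaira--Spencer class
$\kappa(\omega)\in{\rm Ext}^1(\Omega_\Gamma,\mathcal{O}_\Gamma)$. We
consider the condition:

\smallskip
(*) {\it The forms $\omega$ for which $\kappa(\omega)$ is
$\tau$-invariant are the multiples of a single form $\omega_0$, and
${\rm Tr}_\rho\,\omega_0\neq0$ in $H^0(E,\Omega_E)$.}
\smallskip

Write $H^2(S^{[2]},\mathbb{Z})=H^2(S,\mathbb{Z})\oplus\mathbb{Z}\delta$,
where $\delta=-c_1(\mathcal{O}^{[2]})$ has square $-2$. Let
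$L=\nu_*[\Gamma]$. The degree on $E$ of a class $\alpha\in H^2(S)$ is
$L\cdot\alpha$, and the degree of $\delta$ is
$-\deg\rho_*\mathcal{O}_\Gamma=g-1$. Hence $f_*[E]$ is dual, for the
Beauville--Bogomolov form, to
\begin{equation}\label{class}
L-\frac{g-1}{2}\,\delta.
\end{equation}
Let $h$ be the primitive integral class on the ray of (\ref{class}).
Let ${\rm Def}$ be the Kuranishi space of $S^{[2]}$, which is smooth
of dimension $21$, and let ${\rm Def}_h\subset{\rm Def}$ be the smooth
hypersurface along which $h$ remains of type $(1,1)$.

\begin{lemm}\label{deform}
Assume (*). For every $t\in{\rm Def}_h$ close to $0$, the
corresponding fourfold $F_t$ receives a one parameter family of maps
from smooth curves of genus $1$, on whose total space the symplectic
form of $F_t$ is nonzero.
\end{lemm}
{\bf Proof.} Let $\mathcal{N}\rightarrow{\rm Def}$ be the germ of the
space of deformations of $f$ as a map from a varying curve to a fiber
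of the Kuranishi family. Let $N_f$ be the normal sheaf of $f$. The
relative tangent space is $H^0(N_f)$ and the relative obstructions
lie in $H^1(N_f)$. As in \cite{ran}, this gives
$$\dim\mathcal{N}\geq21+\chi(N_f)=21,$$
since $E$ has genus $1$ and $c_1(S^{[2]})=0$. The class of a curve is
a Hodge class, so $\mathcal{N}_{red}$ maps into ${\rm Def}_h$.

By pulling back the universal subscheme, a first order deformation of
$f$ in $S^{[2]}$ gives a deformation of $(\Gamma,\nu,\rho)$. This
defines a linear map $H^0(N_f)\rightarrow H^0(\omega_\Gamma)$. Its
image lies in $\C\,\omega_0$, because $\tau$ extends to the
deformation. It is injective: if the deformation of $(\Gamma,\nu)$ is
trivial, so is that of $\tau$, since $\Gamma$ has no infinitesimal
automorphisms, and then so are those of $E=\Gamma/\tau$ and of $f$.

Thus $h^0(N_f)\leq1$, and $\mathcal{N}_{red}$ embeds over
${\rm Def}_h$ in the germ ${\rm Def}_h\times\C$. By the dimension
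estimate, it is equal to this germ. We get a one parameter family of
maps to $F_t$ which depends holomorphically on $t$. For $t=0$, its
tangent vector at $f$ corresponds to a nonzero multiple of
$\omega_0$. The symplectic form of $S^{[2]}$ is the trace of
$\sigma$, so its contraction with this vector restricts on $E$ to a
nonzero multiple of ${\rm Tr}_\rho\,\omega_0$. It is therefore nonzero
on the total space for $t=0$, and by continuity for small $t$.
\cqfd

\begin{lemm}\label{examples}
There exist data satisfying (*) with $(L^2,g)$ equal to each of
$(2,2)$, $(4,3)$ and $(6,2)$.
\end{lemm}
{\bf Proof.} In each case $R$ denotes the Jacobian ring of the form
under consideration.

\smallskip
{\it The case $(2,2)$.} Let $f_6(x_0,x_1)$ be a sextic with simple
roots which is even in $x_1$. Let $S$ be the double plane
$$y^2=f_6(x_0,x_1)+x_2f_5(x_0,x_1)+x_2^2f_4(x_0,x_1,x_2),$$
with $f_5,f_4$ general. It is smooth by Bertini's theorem. Let
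$\Gamma$ be the curve $x_2=0$. The involution $x_1\mapsto-x_1$ has
two lifts to $\Gamma$, both with quotient of genus $1$. They differ
by the hyperelliptic involution. Hence they act in the same way on
$H^1(T_\Gamma)=R_6$, and their invariant lines in
$H^0(\omega_\Gamma)$ are complementary.

A section of $\omega_\Gamma$ corresponds to a linear form
$l(x_0,x_1)$, and its Kodaira--Spencer class is $lf_5\in R_6$. The
odd part of $R_6$ is the span of $x_0^5x_1$, $x_0^3x_1^3$, $x_0x_1^5$
modulo $x_1\partial_0f_6$ and $x_0\partial_1f_6$, so it has dimension
$1$. As $f_5$ is general, $x_0f_5$ has a nonzero component in it. The
forms with invariant Kodaira--Spencer class thus make up a line
$\C\,\omega_0$. For at least one of the two lifts, $\omega_0$ is not
anti-invariant, and (*) holds for this lift.

\smallskip
{\it The case $(4,3)$.} Let $\Gamma$ be a smooth plane quartic with
equation
$$f_4=x_0^4+x_0^2g_2(x_1,x_2)+g_4(x_1,x_2),$$
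and let $\tau$ be $x_0\mapsto-x_0$. Let $S$ be a general quartic
surface with plane section $\Gamma$. Its equation is
$f_4+x_3f_3(x_0,x_1,x_2)$ modulo $x_3^2$. Sections of $\omega_\Gamma$
correspond to linear forms $l$, the anti-invariant ones to
$l\in\langle x_1,x_2\rangle$, and $\kappa(l)=lf_3\in R_4$.

The socle $R_6$ is even in $x_0$, and the odd part of $R_2$ is
$\langle x_0x_1,x_0x_2\rangle$. By Macaulay duality, $\kappa(l)$ is
invariant if and only if $l$ is orthogonal to
$\langle x_1,x_2\rangle$ for the bilinear form
$$\beta(l,l')=f_3\,x_0\,l\,l'\in R_6\cong\C.$$
The only odd relation in $R_3$ is $\partial_0f_4=4x_0^3+2x_0g_2$, so
$x_0x_1^2$, $x_0x_1x_2$, $x_0x_2^2$ are independent in $R_3$. By
duality again, $\beta$ is nondegenerate on $\langle x_1,x_2\rangle$
for general $f_3$. The orthogonal of this plane is then a line not
contained in it, which is (*).

\smallskip
{\it The case $(6,2)$.} Let $(E,o)$ be an elliptic curve and let
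$a_1,b_1,a_2,b_2\in E$ be general. Embed $E$ as a plane cubic $E_i$
by $|o+a_i+b_i|$. Place the two planes in $\PP^3$ as $x_0=0$ and
$x_1=0$, in such a way that the collinear triples $(o,a_1,b_1)$ and
$(o,a_2,b_2)$ are identified. The two cubic equations are
proportional on the common line, so $E_1\cup E_2$ is defined by
$x_0x_1$ and a cubic $f_3$. Let $S\subset\PP^4$ be given by
$$x_0x_1+x_4l=f_3+x_4f_2=0,$$
with $l$ linear and $f_2$ quadratic, both general. This surface is
smooth away from $x_4=0$ by Bertini's theorem, and it is smooth at
the smooth points of its hyperplane section $E_1\cup E_2$. It is
smooth at the three nodes, because $l$ and $df_3$ do not vanish
there.

Let $\Gamma$ be the union of $E_1$ and $E_2$ glued at $o$ only. Let
$\rho$ be the identity on $E_1$ and $\pm1$ on $E_2$. For both signs,
$(\rho,\nu)$ is an embedding, since $a_1\neq\pm a_2$ and
$b_1\neq\pm b_2$. The space
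$H^0(\omega_\Gamma)=H^0(\Omega_{E_1})\oplus H^0(\Omega_{E_2})$
corresponds to moving $E_1$ and $E_2$ in their elliptic pencils.
These deformations preserve the node, so
$$\kappa(\omega_1,\omega_2)=(\kappa_1(\omega_1),\kappa_2(\omega_2))
\in H^1(T_E)\oplus H^1(T_E).$$
For both signs, $\tau$ acts by exchanging the two summands. The
pencil $|E_1|$ is cut out by the planes $x_4=tx_1$, $x_0=-tl$, so the
image of $\kappa_1$ is spanned by the class of
$x_1f_2-l\,\partial_0f_3$ in the Jacobian ring of $E_1$. This class
is nonzero for general $f_2$. The equation
$\kappa_1(\omega_1)=\kappa_2(\omega_2)$ therefore defines a line. Its
generator has trace $\omega_1\pm\omega_2$, which is nonzero for at
least one sign.
\cqfd

{\bf Proof of Proposition \ref{propexist}.} By (\ref{class}), the
class $h$ in the three examples is $2L-\delta$, $L-\delta$ and
$2L-\delta$. Its square and divisibility are those listed in
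(\ref{types}). For very general $t\in{\rm Def}_h$, the Picard group
of $F_t$ is generated by $h$, and $\pm h$ is ample by Huybrechts'
projectivity criterion \cite{huybrechts}. The conclusion of Lemma
\ref{deform} thus holds on a nonempty open subset, in the classical
topology, of the relevant moduli space. The parameter space of the
varieties $X$ dominates this moduli space, and generic points are
dense in it for the classical topology. So the conclusion holds for
the fourfold $F$ of some generic $X$.

Since $F$ is projective, stable maps to $F$ have an algebraic moduli
space. The nonvanishing of the pulled-back form depends only on a
tangent vector to this space, so we may choose an algebraic curve of
maps along which the form is nonzero. A smooth projective model of
the total space is the required surface $Y$.
\cqfd

\section{Proof of Theorem \ref{main} and some consequences\label{sec3}}

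In each case, $X$ is the zero set of a section of a direct sum
$\mathcal{E}$ of very ample line bundles on $G$. Let
$B\subset H^0(G,\mathcal{E})$ be the open set of transverse sections,
and let $\mathcal{X}\rightarrow B$ be the universal family. Recall
that $CH(G)=H^*(G,\Q)$ and $CH(G\times G)=CH(G)\otimes CH(G)$.

By the Lefschetz theorems, the intersection pairing is nondegenerate
on the image of $H^*(G,\Q)$ in $H^*(X,\Q)$. Choose a graded subspace
of $CH(G)$ mapping isomorphically onto this image. It contains
$CH^i(G)$ for $i\leq c+1$, since restriction is injective in these
degrees. Let $(e_i)$ be a homogeneous basis of this subspace and let
$(e_i^\vee)$ be the dual basis. We define
$$\pi_X:=\Delta_X-\sum_i(e_i\times e_i^\vee)_{\mid X\times X}.$$
This is a symmetric projector, defined on the whole family. It acts
as the identity on homologically trivial cycles and on
$H^{c+2,c}(X)$.

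The following lemma is due to Voisin \cite{genhodgebloch}. We include
the short proof.

\begin{lemm}\label{spread}
Let $\mathcal{Z}\in CH^{2c+2}(\mathcal{X}\times_B\mathcal{X})$ and
let $Z$ be its restriction to a fiber $X\times X$. Then
$\pi_X\circ Z\circ\pi_X=\gamma\,\pi_X$ for some $\gamma\in\Q$.
\end{lemm}
{\bf Proof.} Two distinct points impose independent conditions on
$H^0(G,\mathcal{E})$. The complement of the relative diagonal in
$\mathcal{X}\times_B\mathcal{X}$ is therefore open in a vector bundle
over $G\times G\setminus\Delta_G$. The relative diagonal is
irreducible of codimension $2c+2$. By the localization sequence, $Z$
is the sum of a multiple of $\Delta_X$ and of cycles
$(e\times e')_{\mid X\times X}$ with $e,e'\in CH(G)$. In each such
term, one factor has codimension $\leq c+1$, and its restriction to
$X$ is annihilated by $\pi_X$.
\cqfd

{\bf Proof of Theorem \ref{summand}.} All generic varieties of a
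given type are conjugate under ${\rm Aut}\,\C$. We may thus assume
that $X$ is the one given by Proposition \ref{propexist}. It is the
generic fiber of $\mathcal{X}\rightarrow B$, defined over a subfield
$K\cong\Q(B)$ of $\C$. Let $\eta$ generate $H^{c+2,c}(X)$.

Composing the map $Y\rightarrow F$ with the correspondence between
$F$ and $X$, we get a cycle $\alpha\in CH_{c+2}(Y\times X)$ such that
$\alpha^*\eta\neq0$ in $H^{2,0}(Y)$. This condition is open in
families. After spreading out and specializing, we may therefore
assume that $Y$ and $\alpha$ are defined over $\overline{K}$. We then
replace $Y$ by the surface constructed in Corollary \ref{coroell},
which can also be defined over $\overline{K}$ together with its
projector $\varpi$. Finally we replace $\alpha$ by
$\pi_X\circ\alpha$.

Let $K'\subset\C$ be a finite extension of $K$ over which these data
are defined. Let $(Y_j,\varpi_j,\alpha_j)$, $1\leq j\leq r$, be their
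conjugates under the $K$-embeddings of $K'$ in $\C$. Each pair
$(Y_j,\varpi_j)$ is of the kind described in the proof of Corollary
\ref{coroell}, so it satisfies (1) and (2). The cycle
$$Z:=\sum_j\alpha_j\circ\varpi_j\circ{}^t\alpha_j\in CH^{2c+2}(X\times X)$$
is defined over $K$. It thus extends to
$\mathcal{X}\times_B\mathcal{X}$, and Lemma \ref{spread} gives
$Z=\gamma\,\pi_X$. By (1), we have
$$\int_XZ_*\eta\wedge\overline{\eta}
=\sum_j\int_{Y_j}\alpha_j^*\eta\wedge\overline{\alpha_j^*\eta}.$$
All the terms of this sum are nonnegative and one is positive. Hence
$\gamma\neq0$.

From now on we write $Y$ for the disjoint union of the $Y_j$, and
$\varpi$, $\alpha$ for the sums of the $\varpi_j$ and of the
$\alpha_j$. We have proved
\begin{equation}\label{split}
\pi_X=\gamma^{-1}\,\alpha\circ\varpi\circ{}^t\alpha
\quad\mbox{in }CH(X\times X).
\end{equation}
This exhibits $(X,\pi_X)$ as a direct summand of
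$(Y,\varpi)\otimes\mathbb{L}^c$.
\cqfd

{\bf Proof of Theorem \ref{main}.} Assume first that $X$ is generic,
and keep the notation above. Choose $n_j$ such that
$\wedge^{n_j}\varpi_j$ acts as $0$ on $0$-cycles, and let
$n_0\geq\sum_jn_j$. Among any $n_0$ points of $Y$, at least $n_j$ lie
on $Y_j$ for some $j$. It follows that $\wedge^{n_0}\varpi$ acts as
$0$ on $CH_0(Y^{n_0})$. By the theorem of Bloch and Srinivas
\cite{bs}, it is supported on $D\times Y^{n_0}$ for some divisor $D$.
If $i:\widetilde{D}\rightarrow Y^{n_0}$ is a desingularization of
$D$, we can thus write $\wedge^{n_0}\varpi=\Phi\circ i^*$ for some
correspondence $\Phi$. Formula (\ref{split}) gives
$$\wedge^{n_0}\pi_X=\gamma^{-n_0}\,\alpha^{\otimes n_0}\circ\Phi\circ
\big(i^*\circ{}^t\alpha^{\otimes n_0}\big).$$
The last factor is a cycle of dimension $(c+2)n_0-1$ on
$X^{n_0}\times\widetilde{D}$. Let $T_0$ be the projection of its
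support to $X^{n_0}$. Then $T_0$ has codimension $\geq cn_0+1$, and
$\wedge^{n_0}\pi_X$ is supported on $T_0\times X^{n_0}$. In the same
way, (\ref{split}) shows that $\pi_X$ is supported on $T_1\times X$,
with $T_1$ of codimension $\geq c$.

For $n=an_0+b$ with $a=\lfloor n/n_0\rfloor$, we have
$$\wedge^n\pi_X=\wedge^n\pi_X\circ
\big((\wedge^{n_0}\pi_X)^{\otimes a}\otimes\pi_X^{\otimes b}\big).$$
This cycle is therefore supported on $T\times X^n$, where
$T=T_0^a\times T_1^b$ has codimension $\geq cn+a$. We choose one $n_0$
valid for the three types.

An arbitrary smooth $X$ is a specialization of the generic one, over
a discrete valuation ring. After a finite extension of this ring, $T$
and the rational equivalence above are defined over its fraction
field. The closure of $T$ is flat, so its special fiber has dimension
at most $\dim T$. The specialization homomorphism
\cite[20.3]{fulton} preserves the cycles $\wedge^n\pi_X$. This proves
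the statement on supports for every $X$.

A correspondence supported on $T\times X^n$ annihilates $CH_k(X^n)$
for $k<{\rm codim}\,T$. Since $\wedge^n\pi_X$ is symmetric, it is also
supported on $X^n\times T$, so it annihilates $CH_k(X^n)$ for
$k>\dim T$. This proves (ii). Finally, for $z_i\in CH_c(X)_{hom}$ we
have
$$z_1\wedge\ldots\wedge z_n=n!\,(\wedge^n\pi_X)_*(z_1\times\ldots\times z_n),$$
so (i) is the case $k=cn$ of (ii).
\cqfd

{\bf Proof of Corollary \ref{cororeduction}.} For generic $X$, the
motive $(X,\pi_X)$ is then finite dimensional by Theorem
\ref{summand}. Its cohomology is even, so $\wedge^n\pi_X=0$ for large
$n$ by \cite{kimura}. This relation specializes to every smooth $X$,
and the complement of $(X,\pi_X)$ in $h(X)$ is a sum of powers of
$\mathbb{L}$.
\cqfd

{\bf Proof of Corollary \ref{corohk}.} Let $d=\dim M$ and
$H=CH_1(X)_{hom}$. Since $X$ is a Fano fourfold with $H^3(X,\Q)=0$,
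all homologically trivial cycle classes on $X$ lie in $H$, by
\cite{bs}.

There are a Brauer--Severi variety $\mu:P\rightarrow M$ and a complex
$\mathcal{U}$ on $P\times X$ which restricts to the object
$\mathcal{F}$ at each point above $[\mathcal{F}]\in M$. We use
Markman's formula \cite{markman}
$$\mu^*[\mathcal{F}]=
c_d\big(-Rpr_{P*}(\mathcal{U}\otimes pr_X^*\mathcal{F}^\vee)\big)
\quad\mbox{in }CH^d(P).$$
It was extended to stable complexes by Marian and Zhao \cite{mz},
whose proof uses only stability and $2$-dimensional Serre duality
(see also \cite{shenyin} for Kuznetsov components). Fix
$[\mathcal{F}_0]\in M$ and put
$z_\mathcal{F}={\rm ch}(\mathcal{F}^\vee)-{\rm ch}(\mathcal{F}_0^\vee)\in H$.
By Grothendieck--Riemann--Roch, the right hand side is a polynomial
of degree $\leq d$ in the images of $z_\mathcal{F}$ under fixed
correspondences. We multiply by a cycle of degree $1$ on the fibers of
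$\mu$ and push forward. This gives correspondences $\Phi_k$ from
$X^k$ to $M$, independent of $\mathcal{F}$, such that
\begin{equation}\label{poly}
[\mathcal{F}]=\sum_{k=0}^d\Phi_{k*}(z_\mathcal{F}^{\times k})
\quad\mbox{in }CH_0(M).
\end{equation}

The exterior product map $H^{\otimes l}\rightarrow CH_l(X^l)$ is
$\mathfrak{S}_l$-equivariant. For $l\geq n_0$, it vanishes on
$\bigwedge^{n_0}H\otimes H^{\otimes l-n_0}$ by Theorem \ref{main}(i).
It therefore vanishes on each isotypic component of $H^{\otimes l}$
whose partition has at least $n_0$ rows.

Let $V(H)=\bigoplus_{k=0}^dH^{\otimes k}$ and choose
$N>\sum_{k=0}^d(n_0-1)^k$. The polynomial functor $\bigwedge^NV$
vanishes on a vector space of dimension $n_0-1$. All the Schur
functors occurring in it thus have at least $n_0$ rows. Consequently,
for all $k_1,\ldots,k_N\leq d$, the composite map
$$\textstyle\bigwedge^NV(H)\subset V(H)^{\otimes N}\rightarrow
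H^{\otimes k_1+\ldots+k_N}\rightarrow CH(X^{k_1+\ldots+k_N})$$
is zero. Apply this to the exterior product of the $N$ vectors
$(1,z_{\mathcal{F}_i},\ldots,z_{\mathcal{F}_i}^{\otimes d})$, compose
with $\Phi_{k_1}\otimes\ldots\otimes\Phi_{k_N}$, and sum over the
$k_i$. By (\ref{poly}) we obtain
$[\mathcal{F}_1]\wedge\ldots\wedge[\mathcal{F}_N]=0$. The corollary
follows by multilinearity.
\cqfd

\end{document}
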